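\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{A likelihood analysis of arbitrary functions of a long-memory Gaussian sequence: local asymptotic normality and efficient estimation of the self-similarity parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a long-memory Gaussian sequence $(X_k)$ that is seen only through a known function $G(X_k)$, or through a memoryless random channel. For such data the Whittle and wavelet estimators may converge slowly and have Rosenblatt limits. We prove that the exact likelihood never behaves in this way. For every channel that is not pure noise and every self-similarity index in $(1/2,1)$, the model is locally asymptotically normal at the rate $\sqrt n$, its Fisher information is positive definite, and the maximum likelihood estimator is asymptotically normal and efficient. Every Hermite rank is allowed, and so are even functions such as $x^2$. The main step is a central limit theorem for the hidden sequence conditionally on the data.
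\end{abstract}

\section{Introduction}

A stationary sequence has long memory when its correlations are not summable. The basic Gaussian examples are the fractional Gaussian noise (fGn) and the FARIMA sequences. Their correlations decay as $k^{2H-2}$, where $H\in(1/2,1)$ is the self-similarity index. The classical way to obtain a non-Gaussian model from such a sequence $X$ is to set $Y_k=G(X_k)$. The first example, $G(x)=x^2$, is due to Rosenblatt \cite{Ros}. For $H>3/4$ its normalized partial sums converge to the Rosenblatt process, and functions of higher Hermite rank lead to the other Hermite processes \cite{DM,Ta}. Clipped series, latent Gaussian count series \cite{Jia} and long-memory stochastic volatility models are built in the same way, possibly with additional noise.

In all these models one first wants to estimate $H$. If $X$ itself is observed, the model is locally asymptotically normal (LAN) and the maximum likelihood estimator is efficient, with rate $\sqrt n$ \cite{CGLL,Da}. The results known for $Y$ are quite different. Giraitis and Taqqu \cite{GT} showed that, for polynomial $G$, the Whittle estimator can lose both the rate $\sqrt n$ and the Gaussian limit. Bardet and Tudor \cite{BT} found this phenomenon for the wavelet variation of the Rosenblatt process, whatever the number of vanishing moments. They asked whether it extends to second order polynomials of Gaussian sequences and to other estimators. It was then established for wavelet estimators of Hermite polynomials in \cite{CRTT}. For Hermite processes, asymptotic normality has been recovered by using a sparse part of the data, at the price of a slow rate \cite{AT,LT}. These works do not say whether the slow rates come from the model or from the estimators, nor which estimator is best.

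Our purpose is to answer both questions for the observations $Y_k=G(X_k)$, with no condition on $G$. More generally, $Y_k$ may be drawn from any law depending on $X_k$. Let $\theta$ be the parameter of the spectral density of $X$, which includes $H$. We prove (Theorems \ref{thLAN} and \ref{thMLE}) that, unless $Y$ is independent of $X$, the model is LAN at every $\theta$ and the maximum likelihood estimator satisfies
\[
\sqrt n\,(\widehat\theta_n-\theta)\ \xrightarrow{\ \mathcal D\ }\ \mathcal N\big(0,I(\theta)^{-1}\big),\qquad I(\theta)>0,
\]
where $I(\theta)$ is the Fisher information per observation. {\em The rate, the Gaussian limit and the efficiency do not depend on the Hermite rank, and there is no barrier at $H=3/4$.}

Le Cam and Yang \cite{LY} showed that LAN survives a loss of information on independent observations. For hidden Markov chains, the asymptotic normality of the maximum likelihood estimator is due to Bickel, Ritov and Ryd\'en \cite{BRR}, whose proof rests on exponential forgetting. With a hidden long-memory sequence, the closest result that we know is the recent LAN theorem of Zhang and Xiao \cite{ZX}. It treats additive log-chi-square noise, allows an unknown level and antipersistence, and uses the log-concavity of the conditional law of $X$. For $G(x)=x^2$ neither tool is available: the conditional law of $X$ is an Ising model with long-range random couplings. One has to exclude that this law carries hidden global information which affects the score.

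To do so we take two conditionally independent reconstructions of $X$ and exchange them on a long interval. An exchange at given points costs a power of $n$. If the exponent is small, this cost is paid by the freedom in the choice of the points. For large $H$ it is not small at typical points, and here the Rosenblatt field becomes useful. We show that, for every channel, the data reveal this field at large scales. The observer can therefore find a fractal set of points where the exchange is cheap. This gives a central limit theorem for the hidden score conditionally on the data (Theorem \ref{thCLT}), from which LAN follows.

Several ideas are borrowed. Duplicated variables and the balance between the energy and the entropy of a domain wall come from statistical mechanics \cite{Le,SS}. The truncated second moment argument is that of Gaussian multiplicative chaos \cite{Be}, and the Mellin symbol of Section \ref{secnum} goes back to Herbst \cite{He}. Lemma \ref{lemXi} adapts the central limit theorem for conditionally centered fields \cite{CJ}, and the projection of Section \ref{secCLT} follows the Boltzmann--Gibbs principle \cite{BR}. For the description of the Hermite rank through a shift of the mean, see \cite{BaT}.

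Some questions remain. The channel is known and memoryless, and the hidden sequence is scalar. In particular we treat the sequences whose sums approximate the Hermite processes, and not these processes themselves. We do not address the numerical evaluation of the likelihood.

Section \ref{secP} describes the model and gives the chaos estimates. Section \ref{secX} is devoted to the exchange of two reconstructions, and Section \ref{secCLT} to the conditional central limit theorem. Section \ref{secA} contains the statistical results.

\section{Preliminaries}\label{secP}

\subsection{The model}

Let $\Theta\subset\R^q$ be a compact box. Under $\Pb_\theta$, the sequence $(X_k)_{k\in\Z}$ is stationary, centered and Gaussian, with variance $1$, correlations $\rho_\theta(k)$ and spectral density
\[
f_\theta(\lambda)=\frac1{2\pi}\,|1-e^{i\lambda}|^{-\alpha}\,g_\theta(\lambda),\qquad \alpha=2H-1\in(0,1).
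\]
Let $W^{3,1}$ be the space of periodic functions with three integrable derivatives. We assume the following.
\begin{description}
\item[(A1)] $g_\theta$ is even and positive, and $\theta\mapsto(\alpha,g_\theta)\in(0,1)\times W^{3,1}$ is $C^3$ on a neighborhood of $\Theta$.
\item[(A2)] For every $k_0$, the map $\theta\mapsto(\rho_\theta(k))_{k\ge k_0}$ and its differentials are injective.
\end{description}
Both conditions hold for the fGn with $\theta=H$. They also hold for FARIMA families such that $\theta\mapsto f_\theta$ and its differentials are injective. Indeed, $|1-e^{i\lambda}|^{-\alpha}(g_1+g_2\log|1-e^{i\lambda}|)$, with $g_1,g_2$ analytic, is a trigonometric polynomial only when it vanishes.

The {\it channel} is a Markov kernel $\mathsf K$ from $\R$ to any measurable space. Given $X$, the $Y_k$ are independent with laws $\mathsf K(X_k,\cdot)$, and we observe $Y_{1:n}=(Y_1,\dots,Y_n)$. The choice $\mathsf K(x,\cdot)=\delta_{G(x)}$ gives $Y_k=G(X_k)$. Our only assumption on the channel is:
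\begin{description}
\item[(A3)] $Y_0$ is not independent of $X_0$.
\end{description}
The sequence $(X_k,Y_k)$ is stationary and mixing.

Put $s=\sin(\pi\alpha/2)$ and $R(y)=|y|^{\alpha-1}/(2\Gamma(\alpha)\cos(\pi\alpha/2))$. Let $A_k$ be the Fourier coefficients of $1/(2\pi f_\theta)$, so that $A=(A_{i-j})$ is the inverse covariance matrix, and put $J_k=-A_k$ for $k\neq0$. The Fourier coefficients of $g_\theta$, $\nabla g_\theta$ and $1/g_\theta$ are $O(|k|^{-3})$. Convolving them with the explicit coefficients of $|1-e^{i\lambda}|^{\mp\alpha}$, we get, uniformly in $\theta$,
\begin{gather}
\rho_\theta(k)=g_\theta(0)R(k)+O(|k|^{\alpha-2}),\qquad \nabla\rho_\theta(k)=O(|k|^{\alpha-1}\log|k|),\label{rho}\\
J_k=\frac{s}{\pi g_\theta(0)}\int_0^\infty t^\alpha e^{-t|k|}\,dt+O(|k|^{-2-\alpha}).\label{J}
\end{gather}
For a finite set $I$, the vector $(AX)_I$ is independent of $X_{I^c}$. By Bayes' formula, the law of $X_I$ given $(Y,X_{I^c})$ is therefore
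\begin{equation}\label{post}
\mu(dz)\ \propto\ e^{z\cdot h}\,\mu_I^0(Y_I,dz),\qquad h_i=\sum_{j\notin I}J_{i-j}X_j\quad(i\in I).
\end{equation}
Here $\mu_I^0$ is the posterior for the prior $\mathcal N(0,A_{II}^{-1})$. We write $\E_I=\E[\,\cdot\,|Y,X_{I^c}]$.

We will use the maximal inequality of \cite{Mo}. If the sums of a sequence over all intervals $I$ have $L^p$ norm at most $C|I|^\chi$, with $\chi p>1$, then the maximum of these sums over the subintervals of $I$ obeys a bound of the same form.

\subsection{Chaos expansion of local functions}

A {\it local function} $F$ depends on finitely many $(X_k,Y_k)$ and has moments of all orders. Its translates are denoted by $F_k$. Let $m_F(\mu)$ be the expectation of $F$ when $X+\mu$, $\mu\in\R$, is sent through the channel instead of $X$. The function $m_F$ is smooth, and its order of vanishing at $0$ is called the {\it order} of $F$. Fix $M\ge2$ with $(M+1)(1-\alpha)>1$ on $\Theta$.

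\begin{lemma}\label{lemmom}
For every local function $F$ and every $p\ge2$,
\[
\Big\|\sum_{k=1}^N(F_k-\E F)\Big\|_p\le C\sqrt N+C\sum_{j=1}^M|m_F^{(j)}(0)|\Big(N\sum_{k=1}^Nk^{-j(1-\alpha)}\Big)^{1/2}.
\]
If $F$ is bounded, $C$ is uniform in $\theta$. If $F$ has order greater than $M$, its covariances are absolutely summable.
\end{lemma}
\proof Let $\bar F=\E[F|X]$. Given $X$, the variables $F_k-\bar F_k$ are centered and finitely dependent, so they contribute $O(\sqrt N)$.

The projection of $\bar F$ on the $j$th Wiener chaos is a combination of Wick products $:\!X_{i_1}\cdots X_{i_j}\!:$ whose coefficients add up to $m_F^{(j)}(0)/j!$. By (\ref{rho}), its covariance at lag $k$ is $m_F^{(j)}(0)^2\rho(k)^j/j!+O(k^{\alpha-2})$. Hypercontractivity now gives the bound for the chaoses $j\le M$.

For the rest of the expansion we argue as in \cite{NN}, with the usual operators $D,\delta,L$ of the Malliavin calculus \cite{Nu}. This rest equals $\delta^{M+1}(v)$, where $v$ is obtained by applying $-DL^{-1}$ to it $M+1$ times, and $v\in\mathbb D^{M+1,p}$. By Meyer's inequalities its sum has norm at most $C\sum_{i\le M+1}\|\sum_kD^iv_k\|_p$. The tensors $D^iv_k$ are built on a bounded number of variables near $X_k$, so
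\[
|\langle D^iv_k,D^iv_{k'}\rangle|\le C(1+|k-k'|)^{-(M+1)(1-\alpha)}\,|D^iv_k|\,|D^iv_{k'}|.
\]
The exponent is summable, which gives both remaining claims. \qed

\subsection{The orders of the observable statistics}

Let $\mathcal A$ be the set of bounded local functions of $Y$ alone, and let $\mathcal S\subset\N=\{0,1,\dots\}$ be the set of their finite orders. By (A3) there is a bounded centered function $\varphi$ of $Y_0$ with finite order $r\ge1$. The numbers $a_j=m_\varphi^{(j)}(0)$ do not depend on $\theta$, and Mehler's formula reads
\begin{equation}\label{mehler}
m_{\varphi\varphi_k}(\mu)=\sum_{j\ge0}\frac{\rho(k)^j}{j!}\,m_\varphi^{(j)}(\mu)^2 .
\end{equation}

\begin{lemma}\label{lemS}
Either $\mathcal S=\N$ or $\mathcal S=2\N$. In particular, $\mathcal A$ contains a function of order $2$.
\end{lemma}
\proof Let $F,F'\in\mathcal A$. The expectation of $FF'_k$ is a smooth function of $\mu$ and of the cross-covariances of the two blocks. By (\ref{rho}) these all equal $\rho(k)+o(\rho(k)^2)$. Taylor's formula and Gaussian integration by parts give, together with all derivatives in $\mu$,
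\[
m_{FF'_k}=m_Fm_{F'}+\rho(k)\,m_F^{(1)}m_{F'}^{(1)}+\tfrac12\rho(k)^2\,m_F^{(2)}m_{F'}^{(2)}+o(\rho(k)^2).
\]
The Taylor polynomials of a given degree of the functions $m_F$, $F\in\mathcal A$, form a finite dimensional, hence closed, space. It therefore contains those of the three products above. Thus $\mathcal S$ is closed under addition, and it contains $j+j'-4$ whenever it contains $j,j'\ge2$.

By (\ref{mehler}), $m_{\varphi\varphi_k}^{(2)}(0)=2a_r^2\rho(k)^{r-1}/(r-1)!+O(\rho(k)^r)$, which is nonzero for large $k$. Hence $\mathcal S$ contains $1$ or $2$, and in both cases it contains $2$. So $\mathcal S$ is closed under adding $2$, and under subtracting $2$ from elements $j\ge2$. \qed

\begin{lemma}\label{lemtest}
For every $\theta_0$ there is a vector $F$ of $q$ functions in $\mathcal A$, of order greater than $M$ under $\Pb_{\theta_0}$, such that the differential of $\theta\mapsto\E_\theta F$ at $\theta_0$ is invertible.
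\end{lemma}
\proof Otherwise there is $u\ne0$ such that the linear form $\dot\E F=u\cdot\nabla\E_\theta F|_{\theta_0}$ vanishes on all functions of $\mathcal A$ of order greater than $M$. This form is not zero: by (\ref{mehler}) and (A2), $\dot\E[\varphi\varphi_k]\neq0$ for infinitely many $k$. Let $\ell$ be the largest integer such that $\dot\E$ does not vanish on the functions of order at least $\ell$. Then $\ell\in\mathcal S$, $\ell\ge1$, and
\begin{equation}\label{degen}
\dot\E F=\sum_{j\le\ell}b_j\,m_F^{(j)}(0)\quad(F\in\mathcal A),\qquad b_\ell\ne0.
\end{equation}

Suppose that $F,F'$ have positive orders adding up to $\ell$, and apply (\ref{degen}) to $FF'_k$. As $k\to\infty$, the left side tends to $\dot\E F\,\E F'+\E F\,\dot\E F'=0$, while the right side tends to $b_\ell(m_Fm_{F'})^{(\ell)}(0)\ne0$. This is impossible. By Lemma \ref{lemS}, $\ell$ is thus the least positive element of $\mathcal S$, and $r-\ell\in\mathcal S$.

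Take $F$ of order $r-\ell$ and expand $m_{\varphi F_k}$ in the cross-covariances. A term of degree $i$ contains the factor $m_\varphi^{(i)}(\mu)$. At $\mu=0$ the terms of degree $i<r$ vanish for every $\theta$, so $\dot\E[\varphi F_k]=O(\rho(k)^r\log k)$ by (\ref{rho}). On the other hand, the right side of (\ref{degen}) for $\varphi F_k$ is equivalent to
\[
b_\ell\,a_r\,m_F^{(r-\ell)}(0)\,\rho(k)^{r-\ell}/(r-\ell)!\,.
\]
Since $\ell\ge1$, this is a contradiction. \qed

\section{Exchanging two reconstructions of the hidden sequence}\label{secX}

In Sections \ref{secX} and \ref{secCLT} the parameter is fixed. We multiply $X$ by a constant, and modify the channel accordingly, so that $g(0)=1$.

\subsection{An inequality between two exponents}\label{secnum}

Two exponents will appear: $\gamma_*$ measures the cost of an exchange at the selected points, and $\kappa_*$ measures the rarity of these points. Let
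\[
\gamma_0=\frac{1+\alpha}{\pi}\tan\frac{\pi\alpha}2,\qquad \gamma_1=\frac s\pi\,2^{-\alpha}\Gamma(1+\alpha),\qquad \gamma_*=\Big(\frac1{\gamma_0}+\frac a{\gamma_1}\Big)^{-1}.
\]
If $\alpha\le1/2$, we take $a=0$ and $\kappa_*=0$. If $\alpha>1/2$, we take $a=(2-1/\alpha)\log2$ and
\[
\kappa_*=\frac1{4\pi}\sum_\pm\int_\R\Phi\Big(\frac a{\nu_\pm(\tau)}\Big)d\tau,\qquad
\Phi(t)=\log\frac{(1+t)^2}{1+2t},\qquad
\nu_\pm(\tau)=\frac{|\Gamma(H+i\tau)|^2}{\pi}(\cosh\pi\tau\mp s).
\]
The functions $\nu_\pm$ come from Euler's beta integrals. With $P(\tau)=\Gamma(1-H+i\tau)\Gamma(1-H-i\tau)/\pi$,
\begin{equation}\label{beta}
\int_\R e^{i\tau v}R(2\sinh\tfrac v2)\,dv=P(\tau)\cosh\pi\tau,\qquad \int_\R e^{i\tau v}R(2\cosh\tfrac v2)\,dv=P(\tau)\,s,
\end{equation}
and the reflection formula gives $P(\tau)(\cosh\pi\tau\pm s)=1/\nu_\pm(\tau)$.

\begin{lemma}\label{lemnum}
For every $\alpha\in(0,1)$ we have $2\gamma_*+\kappa_*<1$.
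\end{lemma}
\proof For $\alpha\le1/2$ we have $2\gamma_0\le3/\pi<1$. Let $\alpha>1/2$ and $b=1/\alpha-1\in(0,1)$, so that $a=(1-b)\log2$.

{\it Bound on $\kappa_*$.} Put $S=(\nu_++\nu_-)/2$. The function $\nu\mapsto\Phi(a/\nu)+\log\nu$ is concave, hence
\[
\sum_\pm\Phi(a/\nu_\pm)\le2\Phi(a/S)-\log\big(1-s^2/\cosh^2\pi\tau\big).
\]
The last term contributes $\alpha^2/8$ to $\kappa_*$, by the formula $\int_0^\infty\log(1+\cos\vartheta/\cosh x)\,dx=\pi^2/8-\vartheta^2/2$.

Subtract from the first identity in (\ref{beta}) its value at $\tau=0$, and continue analytically from $\alpha$ to $-\alpha$. With $c=s\Gamma(1+\alpha)/\pi$, this gives
\[
S(\tau)=S(0)+c\int_\R(1-\cos\tau v)\,|2\sinh\tfrac v2|^{-1-\alpha}dv .
\]
The same integral with $|v|$ in place of $|2\sinh\frac v2|$ equals $|\tau|^\alpha$, and $S(\tau)-|\tau|^\alpha\to0$ at infinity by Stirling's formula. So $S-|\tau|^\alpha$ is the Fourier transform of a nonnegative integrable function. Since $e^{-tS}$ is positive definite, expanding $e^{t(S-|\tau|^\alpha)}$ in series shows that $\int e^{-tS}d\tau\le\int e^{-t|\tau|^\alpha}d\tau$. As $\Phi(a/\nu)=\int_0^\infty e^{-t\nu}(1-e^{-at})^2\,dt/t$, we obtain
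\[
\kappa_*-\frac{\alpha^2}8\le\frac1{2\pi}\int_\R\Phi(a|\tau|^{-\alpha})\,d\tau=\frac{2(2^b-1)}{\sin\pi b}\,a^{1+b}\le\frac{2\log^22}{\pi}\,(1-b)^b .
\]
We used $\sin\pi b\ge\pi b(1-b)$ and, by log-convexity, $(2^b-1)/b\le(\log2)^{1-b}$. Since $(1-b)^{b-1}\le e^{1/e}$, the right side is at most $\min\{0.31,\ 0.45(1-b)\}$.

{\it Bound on $\gamma_*$.} By the product formulas for the sine and the cosine, $\alpha\cot(\pi\alpha/2)/(1-\alpha^2)$ increases. It equals $2/3$ at $\alpha=1/2$, whence $1/(2\gamma_0)\ge\pi b/3$. Next, log-convexity gives $2^{1-\alpha}\Gamma(1+\alpha)\le(\pi/2)^{1-\alpha}$, and $s\le e^{-\pi^2(1-\alpha)^2/8}$. Hence $2\gamma_1\le\pi^{-1}\exp(2\log^2(\pi/2)/\pi^2)<1/3$. Therefore
\[
2\gamma_*+\frac{\alpha^2}8\le Q(b):=\frac1{\pi b/3+3(1-b)\log2}+\frac1{8(1+b)^2}.
\]
The function $Q$ is convex, with $Q(0)<0.61$, $Q(1/3)<0.65$ and $Q(1)<0.99$. Thus $Q+0.31<1$ on $[0,1/3]$ and $Q+0.45(1-b)<1$ on $[1/3,1]$. \qed

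From now on we fix $\gamma>\gamma_*$, $\kappa>\kappa_*$ and $\beta>2\gamma$ with $\beta+\kappa<1$.

\subsection{Choosing the cut points with the Rosenblatt field}

Put $L_r=1+|\log(n/r)|$ and $\omega(r)=r^HL_r^{1/4}$. For a sequence $z$ and $x\in\Z$, let
\[
z(x,t)=\sum_ke^{-t|k-x-1/2|}z_k,\qquad \Sigma_r(z,x)=\frac s\pi\int_{1/n}^{1/r}t^\alpha z(x,t)^2\,dt .
\]
We say that $x$ is {\it $K$-good for $z$} if
\begin{itemize}
\item[(i)] $|\sum_{k\in I}z_k|\le K\omega(r)$ for all $r\ge1$ and all intervals $I\subset[x-r,x+r]$;
\item[(ii)] $|z_k|\le K(1+|k-x|)^{\alpha/4}$ for all $k$;
\item[(iii)] $\Sigma_r(z,x)\le\gamma\log(n/r)+K$ for $1\le r\le n$.
\end{itemize}
The energy of a probability $\pi$ on $\Z$ is
\[
\mathcal I(\pi)=\sum_{x,x'}\pi(x)\pi(x')\Big(\frac n{1+|x-x'|}\Big)^\beta .
\]

\begin{prop}\label{propsel}
Let $0<c_1<c_2<1$ and $\varepsilon>0$. There are a constant $K$ and, for large $n$, a probability $\pi$ on $\mathcal U=\Z\cap[c_1n,c_2n]$, depending only on $Y_{1:n}$, such that
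\[
\E\sum_x\pi(x)\,1_{\{x\text{ is not $K$-good for }X\}}\le\varepsilon,\qquad \Pb(\mathcal I(\pi)>K)\le\varepsilon .
\]
\end{prop}
\proof Let $\phi$ be the generalized Gaussian field on $\R$ with covariance $R$, that is, with spectral density $|\lambda|^{-\alpha}/2\pi$. Choose a smooth even function $\chi\geq0$, compactly supported in $(-2\pi,2\pi)$, with $\sum_j\chi^2(\cdot+2\pi j)=1$. Define $\zeta$ by $\widehat\zeta=\chi\,|\lambda|^{\alpha/2}\sqrt{2\pi f}$. We may then take $X_k=\phi(\zeta(\cdot-k))$. Moreover $|\zeta(y)|\le C(1+|y|)^{-3}$ and $\sum_k\zeta(y-k)=1$.

If $\alpha\le1/2$, we take $\pi$ uniform, $V_x=0$ and $w_x=1$, and only Step 3 is needed. If $\alpha>1/2$, the Rosenblatt field $Z(V)=\int V(y):\!\phi(y)^2\!:dy$ is well defined for bounded $V$ with compact support. With small constants $\eta,\varrho>0$, to be chosen in this order, put $r_0=n^\eta$, $r_1=\varrho n$ and
\[
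V_x(y)=a|y-x|^{-\alpha}\,1_{\{r_0\le|y-x|\le r_1\}},\qquad w_x=e^{-Z(V_x)/2}\big/\E e^{-Z(V_x)/2}.
\]
For $V\ge0$, weighting by $e^{-Z(V)/2}$ makes $\phi$ centered Gaussian with covariance $R_V=(R^{-1}+V)^{-1}$. This is the Green function of the symmetric $\alpha$-stable process killed at rate $V$. It is nonnegative and decreases with $V$, both pointwise and as a quadratic form.

\medskip\noindent{\it Step 1: the weights are observable.} By Lemma \ref{lemS} there is $F\in\mathcal A$ with $m_F(\mu)=\mu^2+O(\mu^3)$. The function $F-:\!X_0^2\!:$ has order at least $3$. The second chaos sequence $:\!X_k^2\!:-Z(1_{[k,k+1)})$ has covariances $O(k^{2\alpha-3})$, because $\zeta*R(y)=R(y)+O(|y|^{\alpha-2})$. Since $\alpha>1/2$, Lemma \ref{lemmom} gives $c>0$ such that, for every $p$,
\[
\Big\|\sum_{k=1}^N\big(F_k-Z(1_{[k,k+1)})\big)\Big\|_p\le C_pN^{\alpha-c}.
\]
Put $\widehat Z_x=\sum_kV_x(k)F_k$. Summation by parts, and the fact that $V_x$ has total variation $O(r_0^{-\alpha})$, yield $\|\widehat Z_x-Z(V_x)\|_p\le C_p(r_0^{-c}+r_0^{-\alpha})$. Taking $p$ large, we get $\max_{x\in\mathcal U}|\widehat Z_x-Z(V_x)|\to0$ in probability.

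We define $\pi(x)\propto e^{-\widehat Z_x/2}$. It depends only on $Y_{1:n}$ if $\varrho$ is small. With probability tending to one,
\begin{equation}\label{piw}
\pi(x)\le2w_x\Big/\sum_{x'\in\mathcal U}w_{x'}\qquad\text{for all }x\in\mathcal U.
\end{equation}

\noindent{\it Step 2: the second moment of the weights.} Let $r=1+|x-x'|$. We claim that, with $C$ independent of $n$ and $\varrho$,
\begin{equation}\label{two}
\E[w_xw_{x'}]\le\begin{cases}C(r_1/r)^\kappa,& r\le4r_1,\\ 1+C(r_1/r)^{2-2\alpha},& r>4r_1.\end{cases}
\end{equation}
Differentiating the logarithm of the Laplace transform of $Z$ twice gives
\[
\log\E[w_xw_{x'}]=\frac12\int_0^1\!\!\int_0^1d\sigma\,d\sigma'\iint V_x(y)V_{x'}(y')\,R_{\sigma V_x+\sigma'V_{x'}}(y,y')^2\,dy\,dy'.
\]
The second bound in (\ref{two}) follows from $R_V\le R$.

For the first one, let $\delta>0$ be small and $D=\{y:\Lambda(r+r_0)\le|y-x|\le r_1/2\}$, with $\Lambda$ so large that $|V_{x'}/V_x-1|\le\delta$ on $D$. We have $\int V_x(y)R(y-y')^2dy\le C|y'-x|^{\alpha-1}$. Hence the complement of $D\times D$ contributes at most
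\[
C\int_{D^c}\big(V_x(y)|y-x'|^{\alpha-1}+V_{x'}(y)|y-x|^{\alpha-1}\big)\,dy .
\]
By scaling, the inner and the outer part of $D^c$ both give a bounded amount.

On $D\times D$ we use that both potentials dominate $(1-\delta)V_x1_D$. Let $T$ be the operator $V_x^{1/2}RV_x^{1/2}$ on $L^2(D)$. Since
\[
\int_0^1\!\!\int_0^1\frac{t^2\,d\sigma\,d\sigma'}{(1+(\sigma+\sigma')t)^2}=\Phi(t)
\]
and $\Phi$ increases, this part is at most $(1+\delta)(1-\delta)^{-2}\,\frac12\tr\Phi(T)$.

Put $y-x=\pm e^v$ and separate even and odd functions. Then $T$ becomes the direct sum of two convolution operators truncated to an interval of length $l\le\log(r_1/r)$. Their kernels are in $L^1\cap L^2$, and their symbols are $a/\nu_\pm$ by (\ref{beta}). Szeg\H o's theorem gives $\frac12\tr\Phi(T)=\kappa_*l+o(l)$. (For a power $t^j$, $j\ge2$, in place of $\Phi$ this is dominated convergence, and $\Phi(t)/t^2$ is a uniform limit of polynomials on the spectrum.) This proves (\ref{two}).

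Since $\E w_x=1$, it follows that the variance of $|\mathcal U|^{-1}\sum_xw_x$ is small when $\varrho$ is small. We fix $\varrho$ so that this average exceeds $1/2$ with probability at least $1-\varepsilon/4$. By (\ref{piw}), outside an event of probability $\varepsilon/2$,
\begin{equation}\label{piw2}
\pi(x)\le4w_x/|\mathcal U|\qquad\text{for all }x\in\mathcal U.
\end{equation}
As $\beta+\kappa<1$, (\ref{two}) and Markov's inequality give the assertion on $\mathcal I(\pi)$.

\medskip\noindent{\it Step 3: $x$ is good under the weight $w_x$.} By (\ref{piw2}) it remains to prove that the probability that $x$ is not $K$-good under $w_x\Pb$ tends to $0$ as $K\to\infty$, uniformly in $n$ and $x$.

Under this law $X$ is centered Gaussian, with a smaller covariance than under $\Pb$. So the sum over an interval $I$ has $L^8$ norm at most $C|I|^H$. The maximal inequality and a union bound over $r=2^jn$, $j\in\Z$, give (i). A union bound over $k$ gives (ii).

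For (iii), let $e_t(y)=e^{-t|y-x|}$. We have $X(x,t)=\phi(e_t+e_t')$, where $\langle e_t',Re_t'\rangle=o(t^{-1-\alpha})$ as $t\to0$. Direct integration gives
\[
\frac s\pi\,t^{1+\alpha}\langle e_t,Re_t\rangle=\gamma_0,\qquad \frac s\pi\,t^{1+\alpha}\int|y-x|^\alpha e_t(y)^2\,dy=\gamma_1 .
\]
By the Cauchy--Schwarz inequality, $\langle e,R_Ve\rangle\le\langle e-\tilde e,R(e-\tilde e)\rangle+\int\tilde e^2/V$ for every $\tilde e$ carried by $\{V>0\}$. Take $\tilde e=\vartheta e_t1_{\{V_x>0\}}$ with the $\vartheta$ that minimizes $(1-\vartheta)^2\gamma_0+\vartheta^2\gamma_1/a$. The minimum is $\gamma_*$. Thus, given $\delta>0$, there is $\Lambda$ such that
\[
\frac s\pi\,t^{1+\alpha}\,\E[w_xX(x,t)^2]\le\gamma_*+\delta\qquad\text{for }\Lambda/r_1\le t\le1/(\Lambda r_0).
\]
When $a=0$ this holds for all $t\le1/\Lambda$. For all $t\le1$ the left side is bounded by a constant $C_0$ that does not depend on $\eta$. Since $\log(r_0/r)\le\eta\log(n/r)$, the mean of $\Sigma_r$ is at most $(\gamma_*+\delta+C_0\eta)\log(n/r)+C$. We choose $\delta$ and $\eta$ so that this slope is less than $\gamma$.

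The variance of the nonnegative quadratic form $\Sigma_r$ is at most its variance under $\Pb$. The latter is $O(L_r)$, because $X(x,t)$ and $X(x,t')$ have correlation $O((t/t')^{1-H})$ for $t\le t'$. By hypercontractivity, a deviation of size $cL_r+K$ has probability at most $CL_r^2/(cL_r+K)^4$. Summing over $r=2^{-j}n$ and using the monotonicity of $\Sigma_r$ gives (iii). \qed

\subsection{The exchange}

Given $Y_{1:n}$, let $X$ and $X'$ be independent, each with the conditional law of the whole hidden sequence. Let $0<\varepsilon<1/8$. Apply Proposition \ref{propsel}, with $\varepsilon/6$, to $[\varepsilon n,2\varepsilon n]$ and to $[(1-2\varepsilon)n,(1-\varepsilon)n]$. This gives probabilities $\pi$ and $\pi'$. Given $(Y_{1:n},X,X')$, draw $(x,y)$ from $\pi\otimes\pi'$. Let $\widetilde X$ be equal to $X'$ on $S=(x,y]$ and to $X$ elsewhere.

\begin{prop}\label{propswap}
There is $C_\varepsilon$ such that, for large $n$ and every measurable set $\mathcal E$,
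\[
\Pb\big((\widetilde X,Y_{1:n})\in\mathcal E\big)\le\varepsilon+C_\varepsilon\,\Pb\big((X,Y_{1:n})\in\mathcal E\big)^{1/2}.
\]
\end{prop}
\proof Let $\psi=X-X'$. For $S\subset[1,n]$, let $\Gamma_S$ exchange $X$ and $X'$ on $S$. It changes the sign of $\psi$ on $S$. By (\ref{post}), conditionally on $Y_{1:n}$, the law of $\Gamma_S(X,X')$ has the density
\[
\Lambda_S=\exp\Big(-\sum_{i\in S,\,j\notin S}J_{i-j}\psi_i\psi_j\Big)
\]
with respect to the law of $(X,X')$. In particular $\E[\Lambda_S|Y_{1:n}]=1$. Let $B(S,S')$ be the sum of $J_{i-j}\psi_i\psi_j$ over the pairs $i<j$ that are separated both by $S$ and by $S'$. Then
\begin{equation}\label{LL}
\Lambda_S\Lambda_{S'}=\Lambda_{S\triangle S'}\,e^{-2B(S,S')},\qquad B(S,S')\circ\Gamma_S=-B(S,S').
\end{equation}

Let $\mathcal G_S$ be the event that both $x$ and $y$ are $K$-good for both $X$ and $X'$. We claim that on $\mathcal G_S$, for every other possible interval $S'=(x',y']$,
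\begin{equation}\label{Bb}
2B(S,S')\le\beta\log\frac n{1+|x-x'|}+\beta\log\frac n{1+|y-y'|}+C.
\end{equation}
Every pair in $B(S,S')$ straddles $x+\frac12$ or $y+\frac12$. By (ii), the error term in (\ref{J}) thus contributes a bounded amount, and we may replace $J$ by the integral in (\ref{J}).

Let $I$ be an interval on one side of $x+\frac12$, at distances between $r'$ and $r''\le\infty$ from this point. Put $\psi_t(I)=\sum_{k\in I}e^{-t|k-x-1/2|}\psi_k$. Summation by parts and (i) give
\begin{equation}\label{abel}
|\psi_t(I)|\le Ce^{-tr'/2}\,\omega(r''\wedge t^{-1}).
\end{equation}
A rectangle $I_1\times I_2$ of pairs straddling $x+\frac12$ contributes $\frac s\pi\int_0^\infty t^\alpha\psi_t(I_1)\psi_t(I_2)\,dt$. Recall that $1+\alpha=2H$.

The pairs with $i\le n/2<j$ form at most four rectangles. Each of them straddles $x+\frac12$ or $y+\frac12$, and has one side at distances between $n/4$ and $2n$ from that point. By (\ref{abel}) they contribute a bounded amount.

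The pairs with $j\le n/2$ form the rectangle $I_1=(-\infty,x\wedge x']$, $I_2=(x\vee x',n/2]$. Put $r=1+|x-x'|$. By (\ref{abel}), the range $t\le1/n$ contributes $O(1)$ and the range $t\ge1/r$ contributes $O(L_r^{1/2})$. In the range $1/n\le t\le1/r$, we may replace $I_1$ and $I_2$ by the two half-lines at $x+\frac12$, again with an error $O(L_r^{1/2})$. The product of the two half-line sums is at most
\[
\tfrac14\psi(x,t)^2\le\tfrac12\big(X(x,t)^2+X'(x,t)^2\big).
\]
By (iii), this rectangle contributes at most $\gamma\log(n/r)+CL_r^{1/2}$. The pairs with $i>n/2$ are treated in the same way at $y$. As $\beta>2\gamma$, (\ref{Bb}) follows.

Given $Y_{1:n}$, the law of the exchanged pair, restricted to the event $\mathcal G_S$, has the density
\[
\mathcal D=\sum_{x,y}\pi(x)\pi'(y)\,\Lambda_S\,(1_{\mathcal G_S}\circ\Gamma_S).
\]
We expand $\mathcal D^2$, keep only the first indicator, and use (\ref{LL}), (\ref{Bb}) and $\E[\Lambda_{S\triangle S'}|Y_{1:n}]=1$. Because $\pi$ and $\pi'$ depend only on $Y_{1:n}$, we obtain
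\[
\E[\mathcal D^2|Y_{1:n}]\le C\,\mathcal I(\pi)\,\mathcal I(\pi').
\]
With probability at least $1-\varepsilon$, the event $\mathcal G_S$ holds and both energies are at most $K$. The Cauchy--Schwarz inequality finishes the proof. \qed

\section{The conditional central limit theorem}\label{secCLT}

\subsection{Conditionally centered functions}

Let $\mathcal C$ be the linear span of the functions $\xi=F-\E_IF$, where $I$ is a finite interval and $F$ is a local function of $(X_I,Y_I)$. By (\ref{post}), $\xi$ is a function of $(X,Y_I)$.

Let two configurations agree on $I$, and let $\mu,\mu^*$ and $h,h^*$ be the corresponding laws and fields in (\ref{post}). Exchanging the two variables in $\mu\otimes\mu^*$ shows that
\begin{equation}\label{stab}
\int F\,d\mu-\int F\,d\mu^*=\iint\big(F(z)-F(z')\big)\tanh\frac{(z-z')\cdot(h-h^*)}2\;\mu(dz)\,\mu^*(dz').
\end{equation}
For an interval $I'$, let $X^*$ be obtained from $X$ by redrawing $X_{I'}$ from its law given $Y$ and $X_{I'^c}$. Write $\nabla_{I'}\xi=\xi(X,Y)-\xi(X^*,Y)$.

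\begin{lemma}\label{lemdec}
Let $\xi=F-\E_IF$, and let $I'$ be at distance $r\ge|I|$ from $I$. Then
\[
\|\nabla_{I'}\xi\|_p\le C_p\,\|F\|_{2p}\;r^{-2H}\,|I|^H\,(r\wedge|I'|)^H .
\]
If $\E_{I'}\xi'=0$, then $\|\E[\xi\xi'|Y]\|_1\le\|\nabla_{I'}\xi\|_2\|\xi'\|_2$.
\end{lemma}
\proof In (\ref{stab}), each of $z,z',X_{I'},X^*_{I'}$ has the law of a piece of $X$. By H\"older's inequality it suffices to bound the $L^{2p}$ norm of $\sum_{i\in I,j\in I'}J_{i-j}z_iz^*_j$ for two copies $z,z^*$ of $X$ coupled in any way. By (\ref{J}) and (\ref{rho}), this norm is at most
\[
C\int_0^\infty t^\alpha e^{-tr}|I|^H\big(|I'|\wedge(1+t^{-1})\big)^Hdt+C|I|\,r^{-2-\alpha}(r\wedge|I'|).
\]
This gives the first claim. The second follows from $\E[\xi(X^*,Y)\,\xi'(X,Y)|Y]=0$. \qed

Let $w$ be a local function of order greater than $M$. Since $2H>1$, Lemmas \ref{lemmom} and \ref{lemdec} show that
\[
\langle u,u'\rangle=\sum_{k\in\Z}\E[u\,u'_k]
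\]
converges absolutely on the span of $w$ and $\mathcal C$. (Only finitely many translates of $w$ are correlated with a given $\xi\in\mathcal C$.) It is a nonnegative symmetric form, and we write $|||\cdot|||$ for its seminorm.

For $\xi\in\mathcal C$, let $W_n$ and $\Xi_n$ be the sums of the translates of $w$ and $\xi$ over those $k$ for which all the intervals involved lie in $[1,n]$. Changing a bounded number of terms in these sums will be harmless.

\begin{lemma}\label{lemXi}
Let $\xi\in\mathcal C$ and $\sigma=|||\xi|||$. For every $t$, $\E[e^{it\Xi_n/\sqrt n}|Y]\to e^{-\sigma^2t^2/2}$ in $L^1$. Moreover, with the maximum taken over intervals,
\begin{equation}\label{cvar}
\E\max_{I\subset[1,n]}\Big|\,\E\Big[\Big(\sum_{k\in I}\xi_k\Big)^2\,\Big|\,Y\Big]-\sigma^2|I|\,\Big|=o(n).
\end{equation}
\end{lemma}
\proof Write $\xi=\sum_j\xi^j$ with $\xi^j=F^j-\E_{I^j}F^j$. Let $\chi_n(t)$ be the conditional characteristic function. Given $Y$, the variable $\xi^j_k$ is orthogonal to every function of the configuration redrawn on $I^j+k$. By Lemma \ref{lemdec}, $\|\nabla_{I^j+k}\Xi_n\|_4\le C$. A Taylor expansion gives
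\[
\chi_n'(t)=-t\,\E\Big[e^{it\Xi_n/\sqrt n}\;\frac1n\sum_{j,k}\xi^j_k\,\nabla_{I^j+k}\Xi_n\,\Big|\,Y\Big]+O(n^{-1/2})\qquad\text{in }L^1 .
\]
By the same lemma, up to an error $o(1)$, we may replace $\nabla_{I^j+k}\Xi_n$ by $\sum_{l\in\Z}\nabla_{I^j+k}\xi_l$. After averaging over the redrawing, the sum over $k$ is an ergodic sum with mean $\sigma^2$ per term. Thus $\chi_n'=-\sigma^2t\chi_n+o(1)$ in $L^1$, locally uniformly in $t$, which proves the first claim.

For the second, $\sum_l\|\E[\xi\xi_l|Y]\|_1<\infty$. We truncate the lag $l$ and apply the ergodic theorem to each of the remaining sequences $\E[\xi_k\xi_{k+l}|Y]$. \qed

\subsection{Asymptotic behavior of the remainder}

Let $\xi^*$ be the orthogonal projection of $w$ on the completion of $\mathcal C$. For $0<\delta\le1$, choose $\xi\in\mathcal C$ with $|||\xi-\xi^*|||\le\delta$. Put $u=w-\xi$ and $U_n=W_n-\Xi_n$. We first show that $U_n$ is almost a function of the data and of the hidden sequence outside the window. The exchange then removes the second argument.

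\begin{lemma}\label{lemproj}
We have $\limsup_n\frac1n\|U_n-\E_{[1,n]}U_n\|_2^2\le C\delta$, where $C$ does not depend on $\xi$.
\end{lemma}
\proof Let $\xi^{(n)}=W_n-\E_{[1,n]}W_n$, an element of $\mathcal C$. Since $\E_{[1,n]}\Xi_n=0$,
\[
\|U_n-\E_{[1,n]}U_n\|_2^2=\E[U_n\xi^{(n)}]-\E[U_n\Xi_n].
\]
The second term is $n\langle\xi^*-\xi,\xi\rangle+o(n)$, and $|\langle\xi^*-\xi,\xi\rangle|\le C\delta$.

The first term differs from $\langle u,\xi^{(n)}\rangle$ by the translates of $u$ that are not inside $[1,n]$. By Lemma \ref{lemdec}, their total is $O(\sqrt n\sum_{r\ge1}r^{-2H}(r\wedge n)^H)=O(n^{3/2-H})=o(n)$. Finally $\|W_n\|_4\le C\sqrt n$ by Lemma \ref{lemmom}, so Lemma \ref{lemdec} gives
\[
|||\xi^{(n)}|||^2\le Cn^2+Cn\sum_{r\ge n}(n/r)^{2H}\le Cn^2 .
\]
Hence $|\langle u,\xi^{(n)}\rangle|=|\langle\xi^*-\xi,\xi^{(n)}\rangle|\le C\delta n$. \qed

\begin{prop}\label{proprem}
We have $\displaystyle\lim_{\delta\to0}\limsup_{n\to\infty}\ n^{-1/2}\,\big\|U_n-\E[U_n|Y_{1:n}]\big\|_1=0$.
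\end{prop}
\proof We omit $Y_{1:n}$ from the arguments of functions, and we use $X,X',\widetilde X$ and $S=(x,y]$ from Proposition \ref{propswap}. It suffices to show that $(U_n(X)-U_n(X'))/\sqrt n$ is small in probability, because its second moment is asymptotically bounded, uniformly in $\delta$.

The function $\E_{[1,n]}U_n$ takes the same value at $X$ and at $\widetilde X$. Apply Lemma \ref{lemproj} and Proposition \ref{propswap} to the set $\{|U_n-\E_{[1,n]}U_n|>\varepsilon\sqrt n\}$. If $\delta$ is small enough in terms of $\varepsilon$, then for large $n$
\begin{equation}\label{first}
\Pb\big(|U_n(\widetilde X)-U_n(X)|>2\varepsilon\sqrt n\big)\le3\varepsilon .
\end{equation}

Next we compare $U_n(\widetilde X)$ with $U_n(X')$. Fix $0<c<(H-\frac12)/2$. Call a configuration tame if, for all the translates in $U_n$, the value $|u_k|$ and the second moments of $F_k^j$ and $X_{I^j+k}$ under (\ref{post}) are at most $n^c$. All these variables have moments of every order, so $X$ and $X'$ are tame with probability tending to one. By Proposition \ref{propswap}, $\widetilde X$ is tame with probability at least $1-\varepsilon-o(1)$.

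If an interval or a half-line $I'$ is at distance $r$ from $i$, then $\|\sum_{j\in I'}J_{i-j}\psi_j\|_p\le C_pr^{-H}$. With probability tending to one, all these sums are therefore at most $n^cr^{-H}$, for $i$ and the finite endpoints of $I'$ in $[1,n]$.

On these events, let $k$ be at distance $r$ from $\{x,y\}$, with $r$ larger than the size of the intervals defining $u$. By (\ref{stab}), $u_k(\widetilde X)$ is within $Cn^{2c}r^{-H}$ of $u_k(X')$ if $k\in S$, and of $u_k(X)$ if $k\notin S$. The errors add up to $O(n^{2c+1-H})=o(\sqrt n)$. Hence, with probability at least $1-\varepsilon-o(1)$,
\begin{equation}\label{second}
U_n(\widetilde X)-U_n(X')=\sum_{k\notin S}\big(u_k(X)-u_k(X')\big)+o(\sqrt n).
\end{equation}

The last sum runs over two random intervals of length at most $2\varepsilon n+1$, one at each end of $[1,n]$. The terms $w_k$ contribute at most $C\sqrt{\varepsilon n}$ in $L^2$, by the maximal inequality. Given $Y_{1:n}$, the pair $(x,y)$ is independent of $(X,X')$. So by (\ref{cvar}) the terms $\xi_k$ contribute at most $C|||\xi|||\sqrt{\varepsilon n}+o(\sqrt n)$ in $L^2$. Since $|||\xi|||\le|||w|||+1$, these constants do not depend on $\delta$. With (\ref{first}) and (\ref{second}) we get
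\[
\limsup_{\delta\to0}\ \limsup_{n\to\infty}\ \Pb\big(|U_n(X)-U_n(X')|>3\varepsilon^{1/4}\sqrt n\big)\le C\sqrt\varepsilon .
\]
As $\varepsilon$ is arbitrary, the proof is complete. \qed

We can now state the main probabilistic result.

\begin{theorem}\label{thCLT}
Assume {\rm(A1)} and {\rm(A3)}, and let $w$ be a local function of order greater than $M$. There is a constant $v\in[0,|||w|||^2]$ such that, for every $t$,
\[
\E\Big[\exp\Big(it\,\frac{W_n-\E[W_n|Y_{1:n}]}{\sqrt n}\Big)\,\Big|\,Y_{1:n}\Big]\ \longrightarrow\ e^{-vt^2/2}\qquad\text{in }L^1 .
\]
\end{theorem}
\proof We have $W_n-\E[W_n|Y_{1:n}]=\Xi_n+(U_n-\E[U_n|Y_{1:n}])$. Apply Lemma \ref{lemXi} and Proposition \ref{proprem}, and let $\delta\to0$. The variance is $v=|||\xi^*|||^2$. \qed

\section{Statistical applications}\label{secA}

\subsection{Local asymptotic normality}

Fix an interior point $\theta_0$ of $\Theta$. Unless indicated otherwise, probabilities are taken under $\theta_0$. Let $\mathcal L_n^X(u)$ be the likelihood ratio of $\theta_0+u/\sqrt n$ to $\theta_0$ for $X_{1:n}$, and let $\Delta_n^X(\theta)$ be the score of $X_{1:n}$ divided by $\sqrt n$. Under (A1), Theorems 2.3 and 3.4 of \cite{CGLL} give the following facts. The covariance of $\Delta_n^X(\theta)$ under $\Pb_\theta$ converges, uniformly on $\Theta$, to
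\[
I^X(\theta)=\frac1{4\pi}\int_{-\pi}^\pi\nabla\log f_\theta\,(\nabla\log f_\theta)^\top d\lambda .
\]
At $\theta_0$ we have $\Delta_n^X\xrightarrow{\mathcal D}\mathcal N(0,I^X)$ and $\log\mathcal L_n^X(u)=u\cdot\Delta_n^X-\frac12u^\top I^Xu+o_\Pb(1)$.

The likelihood ratio and the normalized score of the observations are
\[
\mathcal L_n(u)=\E[\mathcal L_n^X(u)|Y_{1:n}],\qquad \Delta_n(\theta)=\E_\theta[\Delta_n^X(\theta)|Y_{1:n}].
\]
For almost all data, the likelihood is positive and $C^1$ in $\theta$, by dominated convergence. Since $\Delta_n^X$ lies in the second chaos, hypercontractivity and Jensen's inequality give, for every $p$,
\begin{equation}\label{scorep}
\sup_n\ \sup_{\theta\in\Theta}\ \E_\theta|\Delta_n(\theta)|^p<\infty .
\end{equation}

\begin{theorem}\label{thLAN}
Assume {\rm(A1)--(A3)}. At every interior point $\theta_0$, the Fisher information of $Y_{1:n}$ divided by $n$ converges to a positive definite matrix $I=I(\theta_0)$. Moreover $\Delta_n=\Delta_n(\theta_0)\xrightarrow{\mathcal D}\mathcal N(0,I)$ and, for every $u\in\R^q$,
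\[
\log\mathcal L_n(u)=u\cdot\Delta_n-\tfrac12u^\top Iu+o_\Pb(1).
\]
\end{theorem}
\proof Let $c(\lambda)=\sum_jc_je^{ij\lambda}$ be a real even trigonometric polynomial with $c(0)=0$, and let $w=\sum_jc_j(X_0X_j-\rho(j))$. Then $m_w\equiv0$, so Theorem \ref{thCLT} applies. We have $|||w|||^2=4\pi\int c^2f^2$. The score identity gives $n^{-1/2}\,\E[W_n\,u\cdot\Delta_n^X]\to\int c\;u\cdot\nabla f$. Therefore
\[
\big\|u\cdot\Delta_n^X-W_n/\sqrt n\big\|_2^2\ \longrightarrow\ \frac1{4\pi}\int_{-\pi}^\pi\big(u\cdot\nabla\log f-4\pi cf\big)^2d\lambda .
\]
The function $(1-\cos\lambda)f$ is bounded and almost everywhere positive, so the functions $cf$ are dense among the even functions of $L^2$. The limit can thus be made arbitrarily small.

By Theorem \ref{thCLT}, the conditional law of $u\cdot(\Delta_n^X-\Delta_n)$ given $Y_{1:n}$ then converges in probability to a law $\mathcal N(0,v(u))$ with nonrandom variance. Fourth moments are bounded, hence
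\[
\E(u\cdot\Delta_n)^2\to u^\top I^Xu-v(u)=:u^\top Iu .
\]
Also $\E e^{iu\cdot\Delta_n^X}=e^{-v(u)/2}\,\E e^{iu\cdot\Delta_n}+o(1)$, which proves the asymptotic normality of $\Delta_n$.

The variables $\mathcal L_n^X(u)$ have mean one, and so has their limit in law. They are thus uniformly integrable. We truncate them, take conditional expectations and remove the truncation. This gives
\[
\mathcal L_n(u)=\exp\big(u\cdot\Delta_n-\tfrac12u^\top I^Xu+\tfrac12v(u)\big)+o_\Pb(1),
\]
which is the expansion.

Finally, take $F$ from Lemma \ref{lemtest}, and let $\bar F_n$ be the average of its observed translates. By the Cauchy--Schwarz inequality and Lemma \ref{lemmom},
\[
|u\cdot\nabla\E_\theta F|\le\sqrt n\,\|u\cdot\Delta_n\|_2\,\|\bar F_n-\E F\|_2\le C\|u\cdot\Delta_n\|_2 .
\]
The left side is nonzero for $u\neq0$. Hence $I$ is positive definite. \qed

\begin{remark}
The expansion also holds when the channel has regular unknown parameters. Suppose that the model for $(X_{1:n},Y_{1:n})$ is LAN, with the additional score $n^{-1/2}\sum_kw(X_k,Y_k)$, where $\E[w|X_0]=0$ and $w$ has all moments. Then $m_w\equiv0$, and the proof above applies. In that case the invertibility of $I$ has to be checked separately.
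\end{remark}

\subsection{Estimation of the parameters}

Let $\widehat\theta_n$ be any measurable maximizer of the likelihood of $Y_{1:n}$ over $\Theta$.

\begin{theorem}\label{thMLE}
Assume {\rm(A1)--(A3)}. At every interior point $\theta_0$,
\[
\sqrt n\,(\widehat\theta_n-\theta_0)=I^{-1}\Delta_n+o_\Pb(1)\ \xrightarrow{\ \mathcal D\ }\ \mathcal N(0,I^{-1}),
\]
with convergence of all moments. Twice the logarithm of the maximal likelihood ratio converges in law to $\chi^2_q$. The estimator $\widehat\theta_n$ is regular and asymptotically efficient, and no estimator has a local asymptotic minimax quadratic risk smaller than $\tr I^{-1}$.
\end{theorem}
\proof We follow the scheme of \cite{IH}. Write $\theta_u=\theta_0+u/\sqrt n$.

{\it Tests.} Let $F$ be as in Lemma \ref{lemtest}. On a neighborhood $\mathcal V$ of $\theta_0$ we have $|\E_\theta F-\E_{\theta_0}F|\ge c|\theta-\theta_0|$. Under $\Pb_\theta$, the numbers $m_F^{(j)}(0)$, $1\le j\le M$, are $O(|\theta-\theta_0|)$. So Lemma \ref{lemmom} gives $c'>0$ such that
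\[
\|\bar F_n-\E_\theta F\|_{L^p(\Pb_\theta)}\le C_p\big(n^{-1/2}+|\theta-\theta_0|\,n^{-c'}\big).
\]
By (\ref{mehler}), $\E_\theta[\varphi\varphi_k]$ is a strictly increasing function of $\rho_\theta(k)\ge0$. By (A2) and compactness, there is a finite vector $F'$ of functions $\varphi\varphi_k$ with $|\E_\theta F'-\E_{\theta_0}F'|\ge c$ outside $\mathcal V$, after decreasing $c$. Its average has fluctuations $O(n^{-c'})$ in every $L^p$. For $1\le r\le C\sqrt n$, let
\[
\mathcal B_r=\big\{|\bar F_n-\E_{\theta_0}F|\le cr/(4\sqrt n)\big\}\cap\big\{|\bar F'_n-\E_{\theta_0}F'|\le c/2\big\}.
\]
Markov's inequality gives, for every $N$,
\[
\Pb_{\theta_0}(\mathcal B_r^c)+\sup_{|u|\ge r/2}\Pb_{\theta_u}(\mathcal B_r)\le C_Nr^{-N}.
\]

{\it The likelihood ratio field.} Let $p=2q$. By (\ref{scorep}),
\[
\E\,\big|\nabla\mathcal L_n^{1/p}(u)\big|^p=p^{-p}\,\E_{\theta_u}|\Delta_n(\theta_u)|^p\le C .
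\]
By Morrey's inequality, $\mathcal L_n$ is tight in the space of continuous functions on each compact set. Hence the expansion of Theorem \ref{thLAN} is locally uniform.

On a box $Q$ with sides between $1$ and $2$, the Gagliardo--Nirenberg inequality for $\mathcal L_n^{1/p}$ reads
\[
\sup_Q\mathcal L_n\le C\Big(\int_Q\mathcal L_n\Big)^{1/2}\Big(\int_Q\mathcal L_n+|\nabla\mathcal L_n^{1/p}|^p\Big)^{1/2}.
\]
It follows that $\E[1_{\mathcal B_r}\sup_Q\mathcal L_n]\le C\sup_{u\in Q}\Pb_{\theta_u}(\mathcal B_r)^{1/2}$. For large $r$, the admissible $u$ with $r\le|u|\le2r$ are covered by $O(r^q)$ admissible boxes contained in $\{|u|\ge r/2\}$. Summing over these boxes and over dyadic $r$, we get
\[
\Pb\big(\sqrt n\,|\widehat\theta_n-\theta_0|\ge r\big)\le\Pb\Big(\sup_{|u|\ge r}\mathcal L_n(u)\ge1\Big)\le C_Nr^{-N}\qquad\text{for every }N.
\]

{\it Conclusion.} The maximizer is tight, and $\log\mathcal L_n$ is locally uniformly close to a strictly concave quadratic function with maximum at $I^{-1}\Delta_n$. This gives the expansion of $\widehat\theta_n$ and the $\chi^2_q$ limit. The tail bound gives the convergence of moments. Regularity follows from Le Cam's third lemma. Efficiency and the lower bound follow from Theorem \ref{thLAN} and from the convolution and local asymptotic minimax theorems for LAN models \cite{IH}. \qed

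\begin{remark}
Let $X$ be the fGn with index $H>3/4$ and let $Y_k=X_k^2-1$. The normalized sums of $Y$ converge to the Rosenblatt process of index $2H-1$, and this approximation is the one used for the simulations in \cite{BT}. By Theorem \ref{thMLE}, this index is estimated from $Y_{1:n}$ at the optimal rate $\sqrt n$, with a Gaussian limit and with the least possible variance. The same holds for $H$ when $G$ is any nonconstant polynomial, as in \cite{CRTT,GT}, or any other measurable function that is not almost everywhere constant.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AT} A. Ayache and C.A. Tudor (2023), Asymptotic normality for a modified quadratic variation of the Hermite process. arXiv:2304.10947.
\bibitem{BaT} S. Bai and M.S. Taqqu (2017), Sensitivity of the Hermite rank. arXiv:1710.01612.
\bibitem{BT} J.-M. Bardet and C.A. Tudor (2010), A wavelet analysis of the Rosenblatt process: chaos expansion and estimation of the self-similarity parameter. Stochastic Process. Appl. 120, 2331--2362.
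\bibitem{Be} N. Berestycki (2017), An elementary approach to Gaussian multiplicative chaos. Electron. Commun. Probab. 22, no. 27.
\bibitem{BRR} P.J. Bickel, Y. Ritov and T. Ryd\'en (1998), Asymptotic normality of the maximum-likelihood estimator for general hidden Markov models. Ann. Statist. 26, 1614--1635.
\bibitem{BR} T. Brox and H. Rost (1984), Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities. Ann. Probab. 12, 742--759.
\bibitem{CRTT} M. Clausel, F. Roueff, M.S. Taqqu and C.A. Tudor (2014), Wavelet estimation of the long memory parameter for Hermite polynomial of Gaussian processes. ESAIM Probab. Stat. 18, 42--76.
\bibitem{CGLL} S. Cohen, F. Gamboa, C. Lacaux and J.-M. Loubes (2011), LAN property for some fractional type Brownian motion. arXiv:1111.1077.
\bibitem{CJ} F. Comets and M. Jan\v zura (1998), A central limit theorem for conditionally centred random fields with an application to Markov fields. J. Appl. Probab. 35, 608--621.
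\bibitem{Da} R. Dahlhaus (1989), Efficient parameter estimation for self-similar processes. Ann. Statist. 17, 1749--1766.
\bibitem{DM} R.L. Dobrushin and P. Major (1979), Non-central limit theorems for non-linear functionals of Gaussian fields. Z. Wahrsch. Verw. Gebiete 50, 27--52.
\bibitem{GT} L. Giraitis and M.S. Taqqu (1999), Whittle estimator for finite-variance non-Gaussian time series with long memory. Ann. Statist. 27, 178--203.
\bibitem{He} I.W. Herbst (1977), Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$. Comm. Math. Phys. 53, 285--294.
\bibitem{IH} I.A. Ibragimov and R.Z. Has'minskii (1981), Statistical Estimation: Asymptotic Theory. Springer.
\bibitem{Jia} Y. Jia, S. Kechagias, J. Livsey, R. Lund and V. Pipiras (2018), Latent Gaussian count time series. arXiv:1811.00203.
\bibitem{Le} J.L. Lebowitz (1974), GHS and other inequalities. Comm. Math. Phys. 35, 87--92.
\bibitem{LY} L. Le Cam and G.L. Yang (1988), On the preservation of local asymptotic normality under information loss. Ann. Statist. 16, 483--520.
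\bibitem{LT} L. Loosveldt and C.A. Tudor (2024), Modified wavelet variation for the Hermite processes. arXiv:2403.05140.
\bibitem{Mo} F. M\'oricz (1976), Moment inequalities and the strong laws of large numbers. Z. Wahrsch. Verw. Gebiete 35, 299--314.
\bibitem{NN} I. Nourdin and D. Nualart (2020), The functional Breuer--Major theorem. Probab. Theory Related Fields 176, 203--218.
\bibitem{Nu} D. Nualart (2006), The Malliavin Calculus and Related Topics, 2nd ed. Springer.
\bibitem{Ros} M. Rosenblatt (1961), Independence and dependence. Proc. Fourth Berkeley Symp. Math. Statist. Probab., vol. 2, 431--443.
\bibitem{SS} B. Simon and A.D. Sokal (1981), Rigorous entropy-energy arguments. J. Statist. Phys. 25, 679--694.
\bibitem{Ta} M.S. Taqqu (1975), Weak convergence to fractional Brownian motion and to the Rosenblatt process. Z. Wahrsch. Verw. Gebiete 31, 287--302.
\bibitem{ZX} C. Zhang and W. Xiao (2026), Local asymptotic normality for partially observed fractional stochastic volatility models with non-Gaussian noise. arXiv:2612.36936.
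\end{thebibliography}
\end{document}
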